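\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbf E}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A linear lower bound for Fr\o yshov's invariant $q_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a homology $3$--sphere $Y$ bound a smooth negative definite $4$--manifold whose homology has no $2$--torsion. Fr\o yshov proved that $q_2(Y)\ge1$ if the intersection form is not diagonal. We show that $q_2(Y)$ is at least a universal positive constant times the rank of the non-diagonal part of the form. This order of growth is optimal. The main step is a theorem on unimodular lattices. It also answers a question of Elkies on characteristic vectors, and it proves the conjecture of Choe and Park that a rational homology sphere bounds only finitely many definite forms up to stabilization.
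\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the size of the definite intersection forms that a given $3$--manifold can bound. All manifolds are smooth, oriented and connected. If $X$ is a compact negative definite $4$--manifold, its intersection lattice $J_X=H_2(X;\Z)/\text{torsion}$ splits uniquely as
\[J_X=m\langle-1\rangle\oplus\tilde J_X,\]
where $\tilde J_X$ has no vector of square $-1$.

In \cite{F}, Fr\o yshov used mod~$2$ instanton homology to define an integer-valued homomorphism $q_2$ on the homology cobordism group. Suppose $Y=\partial X$ is a homology sphere and $H^2(X;\Z)$ has no $2$--torsion. He showed that $q_2(Y)\ge0$, that $q_2(Y)\ge1$ if $\tilde J_X\neq0$, and that $q_2(Y)\ge2$ if $\tilde J_X$ is odd. His general bound \cite[Theorem~1.3]{F} is stronger for particular lattices, but it need not grow with the rank: for $\tilde J_X=-mE_8$ it gives only $q_2(Y)\ge1$.

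\subsection{Statement of main results}

The letter $C$ denotes the same universal constant in all the statements below.

\begin{thm}[Linear lower bound]\label{thm:main}
Let $X$ be a compact negative definite $4$--manifold bounded by an integral homology sphere $Y$. If $H^2(X;\Z)$ has no $2$--torsion then
\[\rank\tilde J_X\le C\,q_2(Y).\]
\end{thm}

The connected sum of $m$ Poincar\'e spheres has $q_2=m$ and bounds $-mE_8$. Thus the theorem is optimal apart from the value of $C$, and $C\ge8$.

The proof passes through a lattice invariant. Let $L$ be a positive definite unimodular lattice. We call $v^2=v\cdot v$ the \emph{norm} of $v$. A vector $w\in L$ is \emph{extremal} if it has minimal norm in $w+2L$. In that case let $\Min(w)$ be the set of vectors of minimal norm in $w+2L$, and let $N(w)$ be their number. Set
\[\rho(L):=\max\{w^2-\log_2N(w): w\in L\text{ extremal}\}.\]
Theorem~\ref{thm:main} is the combination of the next two results.

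\begin{thm}\label{thm:gauge}
For $X$ and $Y$ as in Theorem~\ref{thm:main} one has $q_2(Y)\ge\rho(-\tilde J_X)$.
\end{thm}

\begin{thm}\label{thm:lattice}
Every positive definite unimodular lattice $L$ without vectors of norm $1$ satisfies $\rank L\le C\rho(L)$.
\end{thm}

Theorem~\ref{thm:gauge} comes from adding $\mu$--classes of surfaces to the argument of \cite[Section~8]{F}. Such classes were used with rational coefficients in \cite{F1,F2}. The corresponding mod~$2$ lattice term is due to Scaduto \cite{S}, who anticipated its relevance to $q_2$. The main new ingredient is Theorem~\ref{thm:lattice}.

That theorem also has consequences outside instanton theory. For a positive definite integral lattice $\Lambda$ set
\[s(\Lambda):=\rank\Lambda-\min_\xi\xi^2,\]
where $\xi$ runs through the characteristic covectors, i.e.\ the $\xi\in\Lambda^*$ with $\xi\cdot v\equiv v^2\bmod2$ for all $v\in\Lambda$.

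\begin{thm}[Characteristic vectors]\label{thm:char}
If $\Lambda$ has determinant $\Delta$ and no vectors of norm $1$ then
\[\rank\Lambda\le\frac C2\,s(\Lambda)+\frac{\Delta^5-\Delta}8.\]
\end{thm}

Elkies \cite{E1,E2} classified the unimodular lattices with $s\le8$ and asked whether, in the absence of vectors of norm $1$, the rank is always bounded in terms of $s$. This was known for $s\le24$; see Gaulter \cite{G} and also \cite{NV}. The case $\Delta=1$ of Theorem~\ref{thm:char} gives a positive answer for all $s$.

\begin{thm}[Finiteness]\label{thm:finite}
Let $X$ be a compact negative definite $4$--manifold bounded by a rational homology sphere $Y$. No assumption is made on torsion.
\begin{description}
\item[(i)] If $d$ denotes the Heegaard Floer correction term then
\[\rank\tilde J_X\le2C\max_{\mathfrak t}d(Y,\mathfrak t)+|H_1(Y;\Z)|^5.\]
For given $Y$, only finitely many lattices $\tilde J_X$ occur.
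\item[(ii)] If $Y$ is an integral homology sphere then $\rank\tilde J_X\le4C\,h(Y)$, where $h$ is the instanton $h$--invariant of \cite{F1}.
\end{description}
\end{thm}

The finiteness was conjectured by Choe and Park \cite{CP}. They proved it when $Y$ is spherical or bounds a positive definite $4$--manifold. For general integral homology spheres it was known when $d(Y)\le6$.

It is natural to expect Theorem~\ref{thm:main} to hold with $C=8$. We do not prove this, and our argument gives no useful numerical value of $C$. The first cases do agree with this expectation. The following extends \cite[Theorem~1.8]{F}; compare also \cite{S}.

\begin{prop}\label{prop:small}
Let $X,Y$ be as in Theorem~\ref{thm:main}. Suppose that $q_2(Y)\le1$, or that $q_2(Y)=2$ and $\tilde J_X$ is even. Then $\tilde J_X=-mE_8$ with $0\le m\le q_2(Y)$.
\end{prop}

\subsection{Outline}

Section~\ref{sec:ext} collects elementary facts on extremal vectors. Section~\ref{sec:gauge} contains the gauge theory and proves Theorem~\ref{thm:gauge}. In Section~\ref{sec:further} we prove the last three results above, assuming Theorem~\ref{thm:lattice}.

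Theorem~\ref{thm:lattice} is proved by contradiction in Sections~\ref{sec:I} and~\ref{sec:II}, which depend only on Section~\ref{sec:ext}. Suppose $\rho(L)$ is small compared with the rank. We first show that the lattice vector closest to a typical point of $L\otimes\R$ moves little when the point moves little. We then find a unit cube of large dimension most of whose vertices are close to $L$. These two facts force some edge vector of the cube to be close to the dual lattice $L^*=L$, which is impossible if $L$ has no vectors of norm $1$.

\section{Extremal vectors}\label{sec:ext}

Let $L\subset\R^n$ be a positive definite unimodular lattice of rank $n$. A vector $z\in L$ is extremal if and only if $y\cdot z\le y^2$ for all $y\in L$. For extremal $w$ set
\[D(w):=\{(z-z')/2: z,z'\in\Min(w)\}\subset L.\]
Since $\Min(w)=-\Min(w)$, we have $\Min(w)\subset D(w)$.

\begin{lemma}\label{lem:basic}
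Let $w$ be extremal.
\begin{description}
\item[(i)] Distinct elements of $\Min(w)$ are incongruent modulo $4L$. In particular, $N(w)\le2^n$.
\item[(ii)] Let $z,z'\in\Min(w)$, $a=(z-z')/2$, $b=(z+z')/2$. Then $a$ and $b$ are extremal, $a^2+b^2=w^2$, and
\[\Min(a)\perp\Min(b),\qquad\Min(a)+\Min(b)\subset\Min(w).\]
Hence $D(a)$ and $D(b)$ are contained in $D(w)$.
\item[(iii)] Given $z\in\Min(w)$ and an integer $j\ge0$, at most $\binom{n+j}j$ elements $z'\in\Min(w)$ satisfy $((z-z')/2)^2\le j$.
\end{description}
\end{lemma}

In the situation of (ii) we call $b$ a \emph{complement} of $a$ in $w$.

\begin{proof}
(i) If $z\ne z'$ were congruent modulo $4L$ then $(z+z')/2$ would be a shorter element of $w+2L$.

(ii) The parallelogram law gives $a^2+b^2=w^2$. If $a'\in a+2L$ and $b'\in b+2L$ then $a'\pm b'\in w+2L$, so $a'^2+b'^2\ge w^2$. Thus $a,b$ are extremal. If equality holds then both vectors $a'\pm b'$ lie in $\Min(w)$, and $a'\cdot b'=0$.

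(iii) We use the polynomial method for few-distance sets; compare \cite{RS}. The vectors $x=(z-z')/2$ satisfy $x\cdot z=x^2$. For two of them, the inequality $(x+x')\cdot z\le(x+x')^2$ gives $x\cdot x'\ge0$. Hence the polynomial
\[p_x(y)=\prod_{0\le i<x^2}(x\cdot y-i)\]
is non-zero at $x$ and vanishes at every $x'\neq x$ with $x'^2\le x^2$. The $p_x$ with $x^2\le j$ are therefore linearly independent, and they have degree at most $j$.
\end{proof}

Let $w\ne0$ be extremal, and let $a_1,\dots,a_m\in L$ have even inner product with $w$. Following \cite{F2,S} we consider
\[\eta(w;a_1,\dots,a_m):=\sum_{\{\pm z\}\subset\Min(w)}\ \prod_{i=1}^m\frac{a_i\cdot z}2\ \in\Z/2.\]

\begin{lemma}\label{lem:parity}
For every extremal $w\neq0$ there are such vectors $a_i$ with $0\le m\le\log_2N(w)-1$ and $\eta(w;a_1,\dots,a_m)=1$.
\end{lemma}

\begin{proof}
For $a\cdot w$ even, $f_a(\pm z)=a\cdot z/2\bmod2$ is a function on $\Min(w)/\pm1$. Suppose $f_a(\pm z)=f_a(\pm z')$ for all such $a$. By unimodularity, $(z-z')/2$ is congruent to $0$ or $w$ modulo $2L$. Then $z'\equiv\pm z$ modulo $4L$, so $z'=\pm z$. Thus the $f_a$ separate points.

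Starting from the $N(w)/2$ pairs, we repeatedly split the remaining set by some $f_a$ and keep the smaller part. After at most $\log_2N(w)-1$ steps one pair is left. Its indicator function is a product of that many factors $f_a$ or $1+f_a$. Some monomial in the expansion of this product has odd sum.
\end{proof}

\section{Definite $4$--manifolds}\label{sec:gauge}

We use the notation and analytical set-up of \cite[Sections~6--8]{F}. The mod~$2$ instanton cohomology $I(Y)$ carries endomorphisms $u_2,u_3$ and a homomorphism $\delta_0:I(Y)\to\Z/2$ supported in degree $4$. By \cite[Section~7]{F}, one has $q_2(Y)\ge r_0+1$ whenever there is a class $x\in I(Y)$ with
\begin{equation}\label{eq:crit}
u_3x=0,\qquad\delta_0u_2^rx=0\quad(0\le r<r_0),\qquad\delta_0u_2^{r_0}x=1.
\end{equation}

\begin{prop}\label{prop:mu}
Let $X,Y$ be as in Theorem~\ref{thm:main}, and let $w\in L:=-J_X$ be extremal of norm $k$. If $\eta(w;a_1,\dots,a_m)=1$ and $m\le k-2$ then
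\[q_2(Y)\ge k-m-1.\]
\end{prop}

The case $m=0$ is \cite[Theorem~1.3]{F}. In the notation of \cite{S}, the proposition says that $q_2(Y)\ge f_2(J_X)$. We will verify \eqref{eq:crit} with $r_0:=k-m-2$.

\subsection{Reducibles}

After surgery on loops we may assume $b_1(X)=0$, so that $H^1(X;\Z/2)=0$. Attach a cylindrical end to $X$. Let $E$ be the sum of a trivial real line bundle and a complex line bundle whose Chern class is dual to $w$ modulo torsion. For $\ell\equiv k\bmod4$ there is a moduli space $M_\ell$ of instantons in $E$ with trivial limit, of expected dimension $2\ell-3$.

We need the following facts from \cite[Section~8]{F}. For $\ell<k$ the space $M_\ell$ contains no reducibles. The reducibles in $M_k$ are Abelian, and an odd number of them correspond to each pair $\pm z\in\Min(w)$. The link of each is a copy of $\mathbb{CP}^{k-2}$, on which $w_2$ of the base-point bundle $\mathbb E$ is the mod~$2$ hyperplane class.

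\subsection{Cutting down moduli spaces}

Represent the $a_i$ by closed embedded surfaces $\Sigma_i$ in general position. Choose $m+r_0$ disjoint bands $[t,t+1]\times Y$ in the end. For $i\le m$ let $U_i$ be the union of the $i$th band, a thin neighbourhood of $\Sigma_i$, and a thickened arc joining the two. Call the remaining bands $Z_1,\dots,Z_{r_0}$. We can arrange that no point lies in more than two of the sets $U_i,Z_j$. Each of them contains a band, which is the condition used in \cite[Subsection~8.2]{F} to keep restrictions of instantons irreducible.

Because $a_i\cdot w$ is even, $E|_{\Sigma_i}$ lifts to an $\mathrm{SU}(2)$ bundle, and the coupled Dirac operator on $\Sigma_i$ has index zero. Its determinant line therefore descends to a complex line bundle $\mathcal L_i$ over the space of irreducible connections on $U_i$ modulo the automorphisms that lift to $\mathrm{SU}(2)$. All automorphisms of $E$ over $X$ lift, so $\mathcal L_i$ pulls back to the moduli spaces over $X$. On the link of a reducible belonging to $\pm z$, its Chern class is $\pm a_i\cdot z/2$ times the hyperplane class; see \cite[Sections~5.1 and~5.2]{DK}.

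Choose a generic section of each $\mathcal L_i$, and for each $Z_j$ a generic pair of sections of its base-point bundle. For $0\le r\le r_0$ and any moduli space $M$ over $X$, let $M^{(r)}$ be the set of irreducible points at which the sections of $\mathcal L_1,\dots,\mathcal L_m$ vanish and the first $r$ pairs are linearly dependent. These are $m+r$ conditions of codimension $2$.

\begin{lemma}\label{lem:compact}
Suppose $M$ has irreducible limit and $M^{(r)}$ has expected dimension at most $3$. Then no sequence in $M^{(r)}$ has a reducible limit over $X$, bubbles, or factors through the trivial connection over $Y$.
\end{lemma}

\begin{proof}
We have $\dim M\le2(k-2)+3=2k-1$. A reducible limit would lie in some $M_\ell$ with $\ell\ge k$. It would be followed by a non-constant trajectory leaving the trivial connection, so $\dim M\ge(2k-3)+3+1$, which is impossible.

The limit over $X$ is thus irreducible, and it satisfies each condition whose set $U_i$ or $Z_j$ contains no bubble point. Each bubble lowers the dimension by at least $8$ and releases conditions of total codimension at most $4$. Factorization through the trivial connection lowers the dimension by at least $4$. In either case the limit would lie in a transversely cut space of negative dimension.
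\end{proof}

\subsection{Lower bound on $q_2$}

\begin{proof}[Proof of Proposition~\ref{prop:mu}]
By Lemma~\ref{lem:compact}, counting the $0$--dimensional spaces $M^{(r)}$ with irreducible limit gives a cocycle. Its class $x_r\in I(Y)$ has degree $2(m+r-k)\bmod8$. We claim that
\begin{equation}\label{eq:slide}
u_2x_r=x_{r+1}\quad(r<r_0),\qquad u_3x_0=0.
\end{equation}
For $j=2,3$, cut down the $j$--dimensional spaces $M^{(r)}$ by $w_j(\mathbb E)$. Sliding the base-point out along the end, as in \cite[Proposition~8.4]{F}, shows that the resulting cocycle represents $u_jx_r$. For $j=2$ this is the first equation. For $j=3$, define $\mathbb E$ by restriction to a large compact part of $X$. Since $w\notin2L$ and $H^1(X;\Z/2)=0$, this bundle lifts to a $\mathrm U(2)$ bundle \cite[Proposition~2.1]{F}. A generic section of the lift has no zeros on spaces of dimension at most $3$, and there it determines a nowhere vanishing section of $\mathbb E$. As in \cite[Proposition~8.5]{F}, the cocycle is then a coboundary. Both arguments involve only spaces $M^{(r)}$ of dimension at most $3$, so Lemma~\ref{lem:compact} supplies the compactness they need. This proves \eqref{eq:slide}.

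It remains to compute $\delta_0x_r$. Let $\ell=m+r+2\le k$. If $\ell\not\equiv k\bmod4$ then $x_r$ does not have degree $4$, so $\delta_0x_r=0$. Otherwise, remove from $M_\ell^{(r)}$ small neighbourhoods of the reducibles to obtain a $1$--manifold with boundary. If a sequence in it loses energy, then its limit over $X$ is irreducible, because $M_{\ell'}$ has no reducibles for $\ell'<k$. The dimension count in Lemma~\ref{lem:compact} then applies. So the only ends come from a single trajectory breaking off, and their number is $\delta_0x_r$ modulo~$2$.

If $r<r_0$ there is no boundary, so $\delta_0x_r=0$. If $r=r_0$, the link of a reducible belonging to $\pm z$ contains $\prod_i(a_i\cdot z/2)$ boundary points modulo~$2$. Hence $\delta_0x_{r_0}=\eta(w;a_1,\dots,a_m)=1$, and $x_0$ satisfies \eqref{eq:crit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauge}]
Let $w\in-\tilde J_X$ be extremal of norm $k$. It is also extremal in $-J_X$, with the same set $\Min(w)$. Since $q_2(Y)\ge0$ by \cite[Theorem~1.2]{F}, we may assume $\log_2N(w)<k$. Then the integer $m$ in Lemma~\ref{lem:parity} is at most $k-2$, and Proposition~\ref{prop:mu} gives $q_2(Y)\ge k-m-1\ge k-\log_2N(w)$.
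\end{proof}

\section{Characteristic vectors. Applications}\label{sec:further}

\subsection{Proof of Theorem~\ref{thm:char}}

Let $L$ be positive definite unimodular of rank $n$, and let $w\neq0$ be extremal of norm $k$. For a polynomial $p$ on $\R^n$ set
\[\lambda(p):=\sum_{z\in\Min(w)}(-1)^{((z+w)/2)^2}p(z).\]
If $p$ is homogeneous, the terms $z$ and $-z$ agree when $\deg p\equiv k\bmod2$ and cancel otherwise. Take the monomial given by Lemma~\ref{lem:parity}. If its degree has the wrong parity, multiply it by $a\cdot z$, where $a\cdot w$ is odd. The value of $\lambda$ on the result is twice an odd integer. Hence, if $p$ is homogeneous of least degree $m$ subject to $\lambda(p)\ne0$, then
\begin{equation}\label{eq:m}
m\le\log_2N(w),\qquad m\equiv k\bmod2.
\end{equation}
Since $\lambda(|z|^2p')=k\lambda(p')$ for every $p'$, we may take $p$ harmonic.

\begin{lemma}\label{lem:theta}
$2(k-m)\le s(L)$.
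\end{lemma}

\begin{proof}
As in \cite{E1} we use theta series. Let $\xi$ be a shortest characteristic vector. For $a,b\in L$ and $\tau$ in the upper half-plane set
\[f_{a,b}(\tau):=\Big(\sum_{x\in L+a/2}p(x)\exp\big(\pi i(\tau x^2+x\cdot b)\big)\Big)^8.\]
This depends only on $a,b$ modulo $2L$. The congruence $y^2\equiv y\cdot\xi\bmod2$ and Poisson summation give
\[f_{a,b}(\tau+1)=f_{a,a+b+\xi}(\tau),\qquad f_{a,b}(-1/\tau)=\tau^{4n+8m}f_{b,a}(\tau).\]
Thus $\mathrm{SL}_2(\Z)$ permutes $f_{w,\xi},f_{\xi,w},f_{w,w}$ transitively. The first is non-zero because $\lambda(p)\ne0$. Their product is therefore a non-zero modular form of level one and weight $12n+24m$. It vanishes at the cusp to order at least $2k+\xi^2$, so the valence formula gives $2k+\xi^2\le n+2m$.
\end{proof}

Together with \eqref{eq:m} and Theorem~\ref{thm:lattice}, this proves Theorem~\ref{thm:char} when $\Delta=1$. In general, write $\Delta-1$ as a sum of four squares. Quaternion multiplication gives an integral $4\times4$ matrix $Q$ with $Q^TQ=(\Delta-1)I$. The lattice
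\[U:=\{(x,y)\in(\Lambda^*)^4\oplus(\Lambda^*)^4:y\equiv Qx\bmod\Lambda^4\}\]
is integral and contains $\Lambda^8$ with index $\Delta^4$, so it is unimodular. Its characteristic vectors are characteristic covectors of $\Lambda^8$, whence $s(U)\le8s(\Lambda)$. Write $U=\Z^r\oplus U_0$, where $U_0$ has no vectors of norm $1$. Then $s(U_0)=s(U)$, so $\rank U_0\le4Cs(\Lambda)$.

To bound $r$, suppose $t$ standard basis vectors $e_1,\dots,e_t$ of $\Z^r$ lie in one coset of $\Lambda^8$. This coset is non-zero. Since $Q$ is invertible modulo $\Delta$, it is non-zero in at least two of the eight summands. For $i>1$ the vector $e_1-e_i\in\Lambda^8$ has norm $2$ and so lies in a single summand. This summand is independent of $i$, because no two of these vectors are orthogonal. Hence the $e_i$ have a common non-zero projection $y\in\Lambda^*$ to some summand. Now $e_i\cdot y=y^2\ge1/\Delta$, and Bessel's inequality gives $t\le\Delta$. Therefore $r\le\Delta(\Delta^4-1)$. As $8\rank\Lambda=r+\rank U_0$, the theorem follows.\qed

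\subsection{Proof of Theorem~\ref{thm:finite}}

(i) The determinant of $J_X$ divides $|H_1(Y;\Z)|$. By \cite[Theorem~9.6]{OS}, every spin$^c$ structure $\mathfrak s$ on $X$ satisfies $c_1(\mathfrak s)^2+b_2(X)\le4d(Y,\mathfrak s|_Y)$. Hence $s(-\tilde J_X)\le4\max_{\mathfrak t}d(Y,\mathfrak t)$, and Theorem~\ref{thm:char} gives the bound. Finiteness follows because there are only finitely many definite integral lattices of given rank and determinant.

(ii) Let $L=-\tilde J_X$, and let $w,k,m$ be as above. The polynomials $(a\cdot z)^m$ with $a\in L$ span the homogeneous polynomials of degree $m$, so $\lambda((a\cdot z)^m)\ne0$ for some $a$. Under this condition, \cite[Theorem~2]{F2} applied to $X\#\mathbb{CP}^2$ says that $4h(Y)\ge k-m$; it also gives $h(Y)\ge0$. By \eqref{eq:m} we get $4h(Y)\ge\rho(L)$. Now apply Theorem~\ref{thm:lattice}.\qed

\subsection{Proof of Proposition~\ref{prop:small}}

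Let $L=-\tilde J_X$ and $v\in L$. If $v+2L$ contains some $z\ne\pm v$ with $z^2\le v^2$, then $v$ is the sum of the shorter vectors $(v\pm z)/2$. Hence $L$ is generated by the extremal $w$ with $N(w)=2$. By Theorem~\ref{thm:gauge} these have norm at most $q_2(Y)+1$, so under our hypotheses they have norm $2$. Thus $L$ is a unimodular root lattice, i.e.\ $L=mE_8$. A sum of one root from each summand is extremal, with $w^2=2m$ and $N(w)=2^m$. So $m\le q_2(Y)$.\qed

\section{Lattices with small $\rho$, I}\label{sec:I}

Suppose that Theorem~\ref{thm:lattice} fails for every $C$. Then there is a sequence of non-zero positive definite unimodular lattices $L\subset\R^n$, without vectors of norm $1$, such that $\rho/n\to0$, where $\rho=\rho(L)$. A shortest non-zero vector $w$ has $N(w)=2$. Hence $\rho\ge1$ and $n\to\infty$. We may assume $\rho\le n$.

From now on, ``for large $n$'' and $o(\cdot)$ refer to this sequence, and constants are the same for all its members. By definition of $\rho$,
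\begin{equation}\label{eq:H}
N(w)\ge2^{w^2-\rho}\quad\text{for every extremal $w$.}
\end{equation}
Let $B(R)$ be the ball of radius $R$ about $0$ in $\R^n$. We will often use the bound
\begin{equation}\label{eq:ball}
\vol B(t\sqrt n)\le(2\pi e)^{n/2}t^n\le(5t)^n.
\end{equation}

\subsection{Closest vectors}

Let $V=\{x\in\R^n:|x|\le|x-v|\text{ for all }v\in L\}$ be the Voronoi cell. It is a symmetric convex body of volume $1$. Let $\nu(x)\in L$ be a vector closest to $x$, chosen measurably and so that
\[\phi(x):=x-\nu(x)\in V\]
is $L$--periodic.

\begin{lemma}\label{lem:cover}
$V\subset B(\sqrt{2n})$.
\end{lemma}

\begin{proof}
By \eqref{eq:H} and Lemma~\ref{lem:basic}(i), extremal vectors have norm at most $2n$. We now use a halving argument as in \cite{GMR}. Let $R=\max_x\dist(x,L)$. Given $x$, write $\nu(2x)=w+2v$ with $w$ extremal and $v\in L$. Then $|x-v|\le(R+|w|)/2$. Hence $R\le(R+\sqrt{2n})/2$.
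\end{proof}

We call $x\in\R^n$ \emph{$(\delta,\sigma)$--stable} if $|v-v'|^2\le\delta n$ whenever $v,v'\in L$ satisfy $x\in v+V$ and $\dist(x,v'+V)\le\sigma\sqrt n$.

\begin{prop}\label{prop:stable}
Let $\delta>0$. For all sufficiently small $\sigma>0$ and large $n$, the points of $\R^n/L$ that are not $(\delta,\sigma)$--stable form a set of volume at most $2^{-n}$.
\end{prop}

\begin{proof}
It suffices to treat $\sigma=2^{-r}$, where $r$ is a positive integer with $r\delta\ge26$ and $64\sigma\le\delta$. Let $x$ be an unstable interior point of $V$. Then $x+h\in u+V$ for some $h\in B(\sigma\sqrt n)$ and some $u\in L$ with $u^2>\delta n$. Set $y:=x-u/2$. By Lemma~\ref{lem:cover},
\[|u|\le4\sqrt n,\qquad|y|=\tfrac12|x+(x+h-u)-h|\le2\sqrt n.\]
As $u+V\subset B(6\sqrt n)$, there are at most $30^n$ possible vectors $u$. We fix one and estimate the volume of the corresponding set of $y$.

Let $w\in u+2L$ be extremal, $z\in\Min(w)$, and $v=(u+z)/2\in L$. Adding the inequalities $|x|^2\le|x-v|^2$ and $|x+h-u|^2\le|x+h-v|^2$ gives
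\[\tfrac12(u^2-w^2)+2y\cdot z\le h\cdot(u-z)\le8\sigma n.\]
The same holds for $-z$, and $u^2\ge w^2$. Therefore
\begin{equation}\label{eq:slab}
|y\cdot z|\le4\sigma n,\qquad w^2\ge u^2-16\sigma n\ge3\delta n/4.
\end{equation}
For large $n$, \eqref{eq:H} now gives $N(w)\ge2^{\delta n/2}$.

Consider the $N(w)^r$ points
\[p=\sum_{j=0}^{r-1}2^{j-1}z_j,\qquad z_j\in\Min(w).\]
They lie in one coset of $L$, and by Lemma~\ref{lem:basic}(i) they are distinct. The convex hull $K$ of the cells $p+V$ is thus a symmetric convex body with
\[\vol K\ge N(w)^r\ge2^{13n}.\]
By \eqref{eq:slab} we have $|y\cdot p|\le2n$, while $|y\cdot x'|\le3n$ for $x'\in V$. So $y\in5nK^\circ$, where $K^\circ$ is the polar body. The Blaschke--Santal\'o inequality $\vol K\cdot\vol K^\circ\le(\vol B(1))^2$ and \eqref{eq:ball} give
\[\vol(5nK^\circ)\le125^n\,2^{-13n}.\]
Since $30\cdot125<2^{12}$, summing over $u$ completes the proof.
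\end{proof}

\subsection{Short orthogonal vectors}

\begin{prop}\label{prop:orth}
There are constants $A\ge1$ and $0<\alpha<1$ such that, for large $n$, the lattice $L$ contains $M\ge4\alpha n$ mutually orthogonal primitive vectors $a_1,\dots,a_M$ of norm at most $A$.
\end{prop}

\begin{proof}
We expand $\phi$ in a Fourier series, indexed by $\ell\in L^*=L$. Almost everywhere, $\phi$ is the gradient of the periodic Lipschitz function $\frac12\dist(x,L)^2$. Hence $\hat\phi(\ell)$ is a complex multiple of $\ell$. Since $\vol B(\sqrt n/6)\to0$, we have for large $n$
\begin{equation}\label{eq:total}
\sum_\ell|\hat\phi(\ell)|^2=\int_V|x|^2\,dx\ge\frac n{40}.
\end{equation}
Apply Proposition~\ref{prop:stable} with $\delta=10^{-3}$ and $\sigma\le\sqrt\delta$. Let $x$ be uniform in $V$, and let $h=\sigma g/2$, where $g$ is an independent standard Gaussian vector. With probability $1-o(1)$, the point $x$ is stable and $|h|\le\sigma\sqrt n$. In that case $|\phi(x+h)-\phi(x)|^2\le4\delta n$. In all cases this quantity is at most $8n$. Therefore, for large $n$,
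\[2\sum_\ell|\hat\phi(\ell)|^2\big(1-e^{-\pi^2\sigma^2\ell^2/2}\big)=\Ex|\phi(x+h)-\phi(x)|^2\le\frac n{200}.\]
Put $A=\sigma^{-2}$. The terms of \eqref{eq:total} with $\ell^2>A$ then add up to at most $n/200$. Those with $0<\ell^2\le A$ add up to at least $n/50$.

Let $a_1,\dots,a_M$ be a maximal orthogonal family of primitive vectors of norm at most $A$. If $0<\ell^2\le A$ then $\sum_i(a_i\cdot\ell)^2\ge1\ge\ell^2/A$ by maximality. Since $|a_i\cdot x|\le A/2$ on $V$, Parseval's formula gives
\[\frac{MA^2}4\ge\sum_i\int_V(a_i\cdot x)^2dx=\sum_{\ell\ne0}|\hat\phi(\ell)|^2\sum_i\frac{(a_i\cdot\ell)^2}{\ell^2}\ge\frac n{50A}.\]
So we can take $\alpha=1/(50A^3)$.
\end{proof}

\section{Lattices with small $\rho$, II}\label{sec:II}

We keep the assumptions of Section~\ref{sec:I} and fix vectors $a_i$ as in Proposition~\ref{prop:orth}. For $v\in L$ set
\[S(v):=\{i:a_i\cdot v\text{ is odd}\}.\]
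Then $S(v+v')$ is the symmetric difference of $S(v)$ and $S(v')$. Bessel's inequality gives
\begin{equation}\label{eq:bessel}
|S(v)|\le Av^2.
\end{equation}

\subsection{An approximate cube}

\begin{lemma}\label{lem:w}
There is an extremal vector $w$ with $|S(w)|\ge\alpha n$ such that, for each integer $j\ge0$, the set $D(w)$ has at most $2^{Aj/\alpha}\binom{n+j}j$ elements of norm $j$.
\end{lemma}

\begin{proof}
Choose an extremal $w$ which maximizes $|S(w)|/\alpha-\log_2N(w)$. The $a_i$ are primitive and $L$ is unimodular, so the average of $|S|$ over $L/2L$ is $M/2\ge2\alpha n$. By Lemma~\ref{lem:basic}(i) the maximum is at least $n$. Hence $|S(w)|\ge\alpha n$.

Let $a\in D(w)$ have norm $j$ and complement $b$. Then $|S(b)|\ge|S(w)|-Aj$, so $N(b)\ge2^{-Aj/\alpha}N(w)$ by the choice of $w$. Each $b'\in\Min(b)$ gives a pair $(z,z')=(b'+a,b'-a)$ in $\Min(w)$ with $(z-z')/2=a$. By Lemma~\ref{lem:basic}(iii), the number of such pairs for all $a$ of norm $j$ together is at most $N(w)\binom{n+j}j$.
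\end{proof}

We fix such a vector $w$.

\begin{lemma}\label{lem:T}
For every $\eta>0$ there is a $\tau\in(0,\alpha/4)$ with the following property. For large $n$, every set $I\subset\{1,\dots,M\}$ with $|I|\ge\alpha n/2$ has a subset $T$ of size $t=\lceil\tau n\rceil$ such that
\begin{equation}\label{eq:T}
|S(a)\cap T|\le a^2+\eta t\quad\text{for all }a\in D(w).
\end{equation}
\end{lemma}

\begin{proof}
Choose $T$ uniformly at random, and put $p=2t/(\alpha n)\le1$. A given set of size $i$ lies in $T$ with probability at most $p^i$. Only vectors $a$ of norm $j\le t$ can violate \eqref{eq:T}. By \eqref{eq:bessel}, each does so with probability at most $2^{At}p^{j+\eta t}$. Moreover,
\[\binom{n+j}j\le(n/t)^j(1+t/n)^{n+j}\le(n/t)^je^{2t}.\]
By Lemma~\ref{lem:w}, the probability that \eqref{eq:T} fails is thus at most
\[(t+1)\big(2^{A+A/\alpha}e^2(2/\alpha)\,p^\eta\big)^t.\]
This is less than $1$ if $\tau$ is small and $n$ is large.
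\end{proof}

Set $\beta:=\alpha/(4A)$. It is essential below that $\beta$ does not depend on $\eta$.

\begin{prop}\label{prop:cube}
Let $0<\eta<1$. For large $n$ there are an integer $k\in[\beta n,n]$, a vector $u\in L$, a set $\mathcal A\subset\{\pm1\}^k$ with $|\mathcal A|\ge2^{(1-2\eta)k}$, and a map $\zeta:\mathcal A\to u+2L$ such that
\[|\zeta(\eps)\cdot\zeta(\eps')-\eps\cdot\eps'|\le3\eta k\quad\text{for all }\eps,\eps'\in\mathcal A.\]
\end{prop}

\begin{proof}
Let $t$ be as in Lemma~\ref{lem:T}, and take $n$ so large that $\rho\le\eta t$. Put $m=\lceil\beta n/t\rceil$ and $k=mt$. Starting from $w_0=w$ we construct extremal vectors $u_j,w_j$ for $j=1,\dots,m$.

Suppose that $D(w_{j-1})\subset D(w)$ and
\begin{equation}\label{eq:ind}
|S(w_{j-1})|\ge\alpha n-2At(j-1).
\end{equation}
The right-hand side is at least $\alpha n/2$, so we can choose $T\subset S(w_{j-1})$ as in Lemma~\ref{lem:T}. Let $u_j$ be a shortest element of $D(w_{j-1})$ with $S(u_j)\supset T$; the vector $w_{j-1}$ is one candidate. Let $w_j$ be a complement of $u_j$ in $w_{j-1}$. Define
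\[\pi:\Min(u_j)\to\{\pm1\}^T,\qquad\pi(z)_i=(-1)^{a_i\cdot(u_j-z)/2}.\]
Let $z,z'\in\Min(u_j)$, $a=(z-z')/2$ and $b=(z+z')/2$. Both $a$ and $b$ lie in $D(u_j)\subset D(w_{j-1})$. The sign vectors $\pi(z),\pi(z')$ differ exactly on $S(a)\cap T$ and agree exactly on $S(b)\cap T$.

If $\pi(z)=\pi(z')$ then $S(b)\supset T$, so $b^2\ge u_j^2$ and $a=0$. Thus $\pi$ is injective, and \eqref{eq:H} gives
\[a^2+b^2=u_j^2\le t+\eta t.\]
If $d$ is the Hamming distance between $\pi(z)$ and $\pi(z')$, then \eqref{eq:T} gives
\[a^2\ge d-\eta t,\qquad b^2\ge t-d-\eta t.\]
Hence both $a^2-d$ and $b^2-(t-d)$ lie in $[-\eta t,2\eta t]$. Since $z\cdot z'=b^2-a^2$ and $\pi(z)\cdot\pi(z')=t-2d$, we obtain
\begin{equation}\label{eq:block}
|z\cdot z'-\pi(z)\cdot\pi(z')|\le3\eta t.
\end{equation}
The case $z=z'$ above also shows that $u_j^2\ge t-\eta t$. By \eqref{eq:H}, the image $\mathcal A_j$ of $\pi$ has at least $2^{(1-2\eta)t}$ elements. Finally, $D(w_j)\subset D(w_{j-1})$ and $|S(u_j)|\le2At$. So \eqref{eq:ind} holds at the next step.

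For $j'>j$ we have $\Min(u_{j'})\subset D(w_j)$, and $D(w_j)$ is orthogonal to $\Min(u_j)$ by Lemma~\ref{lem:basic}(ii). Set $\mathcal A=\prod_j\mathcal A_j$ and $u=\sum_ju_j$, and let $\zeta$ be the sum of the $m$ maps $\pi^{-1}$. Adding the estimates \eqref{eq:block} proves the proposition.
\end{proof}

\subsection{An orthonormal frame}

We write $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_\infty$ for the trace, Hilbert--Schmidt and operator norms of a matrix.

\begin{prop}\label{prop:frame}
Let $\theta>0$. For large $n$ there are a point $p\in\R^n$ and $k\ge\beta n$ orthonormal vectors $e_1,\dots,e_k\in\R^n$ such that at least half of the points
\[p(\eps):=p+\tfrac12\sum_l\eps_le_l,\qquad\eps\in\{\pm1\}^k,\]
lie within distance $\theta\sqrt n$ of $L$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:cube} with a small $\eta$. All implied constants in this proof are absolute. Let $\eps$ be uniform in $\{\pm1\}^k$ and let $d(\eps)$ be its Hamming distance to $\mathcal A$. The bounded differences inequality gives
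\[2^{-2\eta k}\le\Pr(d=0)\le\exp(-2(\Ex d)^2/k),\]
so $\Ex d\le\sqrt\eta\,k$. Extend $\zeta$ to $\{\pm1\}^k$ by using a nearest point of $\mathcal A$. For \emph{any} joint distribution of two uniform sign vectors $\eps,\eps'$ we then have
\begin{equation}\label{eq:couple}
\big|\Ex\big(\zeta(\eps)\cdot\zeta(\eps')-\eps\cdot\eps'\big)\big|\le3\eta k+4\Ex d\le7\sqrt\eta\,k.
\end{equation}

We first show that $\zeta$ is nearly linear. Write $\zeta$ as a multilinear polynomial in $\eps$, and let $W_j$ be the mean square length of its part of degree $j$. Let the pairs $(\eps_l,\eps'_l)$ be independent, with correlation $s\in[0,1]$. Then \eqref{eq:couple} says that $f(s):=\sum_js^jW_j$ differs from $sk$ by at most $7\sqrt\eta\,k$. Now
\[W_0=f(0),\qquad\tfrac12\sum_{j\ge2}W_j\le f(0)+f(1)-2f(\tfrac12).\]
Hence the linear part $F:\R^k\to\R^n$ of $\zeta$ satisfies
\begin{equation}\label{eq:lin}
\Ex|\zeta(\eps)-F\eps|^2=O(\sqrt\eta\,k).
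\end{equation}
Put $Q=F^TF-I$. Since $\Ex|\zeta|^2=O(k)$, it follows from \eqref{eq:couple}, \eqref{eq:lin} and the Cauchy--Schwarz inequality that
\begin{equation}\label{eq:Q}
|\Ex(\eps\cdot Q\eps')|=O(\eta^{1/4}k)
\end{equation}
for every joint distribution as above.

Next we show that $F$ is nearly an isometry, using Krivine's device \cite{K}. Choose a symmetric orthogonal matrix $U$ with $\operatorname{tr}(QU)=\|Q\|_1$. Let $R_{jl}=\sin(cU_{jl})$, where $\sinh c=1$. The operator norm is submultiplicative for the entrywise product, so the power series of the sine gives $\|R\|_\infty\le\sinh c=1$. There are therefore standard Gaussian vectors $g,g'\in\R^k$, jointly Gaussian, with $\Ex g_jg'_l=R_{jl}$. Their sign vectors $\eps,\eps'$ are uniform, and
\[\Ex\,\eps_j\eps'_l=\frac2\pi\arcsin R_{jl}=\frac{2c}\pi U_{jl}.\]
So \eqref{eq:Q} gives $\|Q\|_1=O(\eta^{1/4}k)$.

Write $F=F_0(F^TF)^{1/2}$ with $F_0:\R^k\to\R^n$ an isometric embedding. Since $(\sqrt x-1)^2\le|x-1|$ for $x\ge0$, we have $\|F-F_0\|_2^2\le\|Q\|_1$. Thus
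\[\Ex|\zeta(\eps)-F_0\eps|^2=O(\eta^{1/4}n).\]
Let the $e_l$ be the columns of $F_0$, and let $p=u/2$. Since $(u+\zeta(\eps))/2\in L$, the proposition follows from Markov's inequality when $\eta$ is small enough.
\end{proof}

Given such a frame, define a $2\pi$--Lipschitz map
\[\chi:\R^n\to\mathbb C^k,\qquad\chi_l(x)=\exp(2\pi i\,e_l\cdot x).\]
If the $e_l$ belonged to $L$ then $\chi$ would be constant on $L$. The next lemma, a large sieve estimate, is an approximate substitute.

\begin{lemma}\label{lem:sieve}
Let $0<\kappa<\delta/8$, and apply Proposition~\ref{prop:frame} with $\theta=\kappa/100$. For large $n$, the set $\chi(L\cap B(5\sqrt n))$ can be covered by at most $e^{\kappa n}$ balls of radius $\sqrt{\delta n}$.
\end{lemma}

\begin{proof}
Otherwise there are $m=\lfloor e^{\kappa n}\rfloor+1$ vectors $v_j\in L\cap B(5\sqrt n)$ whose images under $\chi$ are pairwise at least $\sqrt{\delta n}$ apart. Let $f_j(\eps)=\exp(2\pi i\,v_j\cdot p(\eps))$. For $j\ne j'$, the inequality $|\cos x|\le\exp(-\frac12\sin^2x)$ gives
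\[|\Ex f_j\bar f_{j'}|=\prod_l|\cos(\pi e_l\cdot(v_j-v_{j'}))|\le e^{-|\chi(v_j)-\chi(v_{j'})|^2/8}\le e^{-\delta n/8}.\]
So the Gram matrix of the $f_j$ has operator norm at most $2$. Let $H$ be the matrix with entries $2^{-k/2}f_j(\eps)$, where $\eps$ runs only through those sign vectors for which $\dist(p(\eps),L)\le\theta\sqrt n$. Then
\[\|H\|_\infty\le\sqrt2,\qquad\|H\|_2^2\ge m/2.\]

Since $L$ is integral, $f_j(\eps)=\exp(2\pi i\,v_j\cdot\phi(p(\eps)))=\exp(i\,x_j\cdot y_\eps)$, where
\[x_j=\sqrt{2\pi\theta/5}\;v_j,\qquad y_\eps=\sqrt{10\pi/\theta}\;\phi(p(\eps)).\]
For the $\eps$ under consideration, $|x_j|^2$ and $|y_\eps|^2$ are at most $10\pi\theta n$. The expansion
\[\exp(i\,x\cdot y)=\sum_{d\ge0}\frac{i^d}{d!}\,x^{\otimes d}\cdot y^{\otimes d}\]
expresses the left-hand side as an inner product of two vectors in a Hilbert space. One depends only on $x$ and the other only on $y$, and their squared lengths are $e^{|x|^2}$ and $e^{|y|^2}$. This factors $H$ into two Hilbert--Schmidt operators and gives $\|H\|_1\le\sqrt m\,e^{10\pi\theta n}$. From $\|H\|_2^2\le\|H\|_1\|H\|_\infty$ we get $m\le8e^{20\pi\theta n}$. As $20\pi\theta<\kappa$, this is false for large $n$.
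\end{proof}

\subsection{Proof of Theorem~\ref{thm:lattice}}

Put $\delta=\beta/300$, choose $\sigma$ as in Proposition~\ref{prop:stable}, and put $\kappa=\min(\delta,\sigma^2)/10$. Let $\chi$ be as in Lemma~\ref{lem:sieve}. Let $x$ be uniform in $V$ and let $g,g'$ be standard Gaussian vectors in $\R^n$, all three independent. We estimate
\[\Phi:=\Ex\,|\chi(\nu(x+g))-\chi(\nu(x+g'))|^2\]
in two ways.

\medskip\noindent\textbf{Upper bound.} Let $\gamma$ be the standard Gaussian measure, and set
\[G_x:=\{g\in B(2\sqrt n):x+g\text{ is $(\delta,\sigma)$--stable}\}.\]
By Proposition~\ref{prop:stable}, $\gamma(G_x)\ge1/2$ with probability $1-o(1)$. Fix such an $x$. For $g\in G_x$, Lemma~\ref{lem:cover} gives $|\nu(x+g)|\le5\sqrt n$. By Lemma~\ref{lem:sieve} there are a point $\chi_*\in\mathbb C^k$ and a set $G\subset G_x$ with $\gamma(G)\ge e^{-\kappa n}/2$ such that
\[|\chi(\nu(x+g))-\chi_*|\le\sqrt{\delta n}\quad\text{for }g\in G.\]
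We apply the Gaussian concentration inequality (see \cite{Le})
\[\gamma(G)\cdot\gamma\{g:\dist(g,G)\ge t\}\le e^{-t^2/4}\]
with $t=\sigma\sqrt n$. It shows that, outside an event of probability at most $2e^{(\kappa-\sigma^2/4)n}=o(1)$, the vector $g$ is within $\sigma\sqrt n$ of some $g_0\in G$. Because $x+g_0$ is stable, we then have
\[|\chi(\nu(x+g))-\chi_*|\le(2\pi+1)\sqrt{\delta n}\le8\sqrt{\delta n}.\]
The same applies to $g'$. The integrand of $\Phi$ never exceeds $4n$, so
\[\Phi\le256\,\delta n+o(n).\]

\medskip\noindent\textbf{Lower bound.} For each $l$ we have $\chi_l(\nu(y))=\chi_l(y)\psi_l(y)$, where the function $\psi_l(y)=\chi_l(-\phi(y))$ is $L$--periodic and has modulus $1$. Expanding $\psi_l$ in a Fourier series and averaging first over $x$ gives
\[\Ex\,\chi_l(\nu(x+g))\overline{\chi_l(\nu(x+g'))}=\sum_{\ell\in L}|\hat\psi_l(\ell)|^2\exp(-4\pi^2|e_l+\ell|^2).\]
Here $|e_l|=1$, while every $\ell\in L$ has length $0$ or at least $\sqrt2$. So $|e_l+\ell|\ge\sqrt2-1$, and the sum is less than $1/2$. Each coordinate therefore contributes at least $1$ to $\Phi$, and
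\[\Phi\ge k\ge\beta n=300\,\delta n.\]

For large $n$ the two bounds are incompatible. This proves Theorem~\ref{thm:lattice}, and with it Theorem~\ref{thm:main}.\qed

\end{document}
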